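\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainresult}{Theorem}
\newtheorem{maincorollary}[mainresult]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Wu}{W^{u}}
\newcommand{\tM}{\widetilde M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\dv}{div}

\title{Rigidity from a single horosphere for closed negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Besson, Courtois and Hersonsky asked whether the geometry of the horospheres of a closed negatively curved manifold of dimension at least three determines the geometry of the manifold. We prove that one horosphere, with its first and second fundamental forms, determines the universal cover up to isometry. The first fundamental form alone recognizes every rank one symmetric space. In all other cases it determines the geodesic flow up to finite covers and time rescaling.
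\end{abstract}

\section{Results}

In this paper a \emph{negatively curved manifold} is a closed connected $C^\infty$ Riemannian manifold $M$ of dimension $n\geq3$ and negative sectional curvature. By a horosphere of $M$ we mean a horosphere in the universal cover $\tM$. It carries an induced Riemannian metric $h$ and a second fundamental form $U$. Let $H_1$ and $H_2$ be horospheres of negatively curved manifolds $M_1$ and $M_2$. A diffeomorphism $\phi\colon H_1\to H_2$ is an \emph{isometry} if $\phi^*h_2=h_1$. We call it a \emph{congruence} if also $\phi^*U_2=U_1$. We assume no relation between the fundamental groups, and $\phi$ is given on one horosphere only.

Besson, Courtois and Hersonsky asked whether the geometry of the horospheres determines the geometry of $M$ \cite[Question~0.1]{BCH1}. The earlier answers known to us compare $M$ with a symmetric model. On the extrinsic side, Foulon and Labourie \cite{FL} showed that if the horospheres have constant mean curvature, then the Anosov splitting is smooth; by \cite{BFL,BCG}, $M$ is then locally symmetric. On the intrinsic side, Besson, Courtois and Hersonsky gave conditions on a horosphere, such as flatness, which force constant curvature \cite{BCH1,BCH2}.

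A second line of work starts from a map defined on the whole unit tangent bundle. Marcus \cite{Marcus}, Abe \cite{Abe} and Burniol Clotet \cite{Burniol} recovered Anosov flows on $3$-manifolds from homeomorphisms between their strong unstable foliations. Gogolev \cite{Gogolev} recently extended this to higher dimensions, for a class of flows which includes geodesic flows in negative curvature. We adapt the mechanism of these papers to a map defined on a single leaf. It gives a positive answer to the question when the geometry of a horosphere is understood to include both fundamental forms.

\begin{mainresult}\label{thm:congruence}
Let $H_1$ and $H_2$ be horospheres of negatively curved manifolds $M_1$ and $M_2$. Every congruence $H_1\to H_2$ extends to an isometry $\tM_1\to\tM_2$. If $M_1$ is not locally symmetric, then the extension descends to an isometry between finite covers of $M_1$ and $M_2$.
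\end{mainresult}

This is a global phenomenon. Locally, the two fundamental forms prescribe only the $1$-jet of the ambient metric along a hypersurface. From the induced metric alone we obtain the following.

\begin{mainresult}\label{thm:intrinsic}
Suppose that a horosphere of a negatively curved manifold $M_1$ is isometric to a horosphere of a negatively curved manifold $M_2$. Then one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Both manifolds are locally symmetric. Either both have constant curvature, or $\tM_1$ and $\tM_2$ are isometric.
\item Neither manifold is locally symmetric. There are finite covers $M_i'\to M_i$, a number $\lambda>0$ and a homeomorphism $\psi\colon T^1M_1'\to T^1M_2'$ such that the geodesic flows satisfy
\[
 \psi\circ X_1^t=X_2^{\lambda t}\circ\psi,\qquad t\in\R.
\]
In particular, $M_1'$ and $M_2'$ have isomorphic fundamental groups and proportional marked length spectra.
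\end{enumerate}
\end{mainresult}

The exception in (i) is necessary, because horospheres in constant curvature are flat whatever the constant is. The two alternatives are separated by the next theorem, which is an intrinsic counterpart of the theorem of Foulon and Labourie.

\begin{mainresult}\label{thm:symmetric}
For a negatively curved manifold $M$ the following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $M$ is locally symmetric;
\item some horosphere of $M$ has constant scalar curvature;
\item some horosphere of $M$ has a non-zero Killing field.
\end{enumerate}
\end{mainresult}

We do not prove that the covers in Theorem~\ref{thm:intrinsic}(ii) are always isometric. Thus the purely intrinsic form of the question is settled here when one of the manifolds is locally symmetric, while in general it is only reduced to the marked length spectrum conjecture of Burns and Katok \cite{BK}. That conjecture would make $M_1'$ and $M_2'$ homothetic. The ratio would be $1$, since the scalar curvatures of their horospheres have the same non-zero supremum norm. For Einstein metrics, which need not be locally symmetric \cite{FP}, the conjecture can be avoided.

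\begin{maincorollary}\label{cor:einstein}
Let $M_1$ and $M_2$ be negatively curved Einstein manifolds with the same Einstein constant. Then every isometry from a horosphere of $M_1$ to a horosphere of $M_2$ extends to an isometry $\tM_1\to\tM_2$.
\end{maincorollary}

\subsection*{Comments on the proofs}
We take three ideas from \cite{Gogolev} and its predecessors. Non-integrability of the strong foliations detects a small stable displacement between two unstable leaves as a displacement along the flow. Minimality makes such displacements, and ranks of invariant bundles, constant. Correcting maps then produce a conjugacy. Section~\ref{sec:correcting} repeats that argument for geodesic flows and is not new.

The main new step is to construct the equivalence of foliations, which those papers assume. For this we apply the first idea to pairs of nearby isometric horospheres, in the spirit of Ratner's work on joinings \cite{Ratner}. Such pairs either do not exist or make the horospheres homogeneous. The homogeneous case is handled in Section~\ref{sec:scalar}. As in \cite{FL}, we aim there at smoothness of the Anosov splitting; the new ingredient is a signature obstruction for solutions of the Riccati equation.

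\section{Preliminaries}
\label{sec:preliminaries}

Let $M=\Gamma\backslash\tM$ be a negatively curved manifold with curvature in $[-\kappa_1^2,-\kappa_0^2]$, and put $m=n-1$. We write $X^t$ for the geodesic flow and $\pi$ for the footpoint projection. For a horosphere $H$, let $b_H$ be the Busemann function which vanishes on $H$ and increases away from the center. Put $H^t=\{b_H=t\}$.

We identify $H$ with the set of its outer unit normals, which is a leaf of the strong unstable foliation $\Wu$. Then $X^t$ maps $H$ to $H^t$, and $h$ and $U$ become tensors along $\Wu$ on $T^1M$. We also regard $U(v)$ as a symmetric operator on $v^\perp$. The following facts are standard; see \cite{HI,KH,Plante}.

\begin{enumerate}[label=\textup{(H\arabic*)}]
\item Horospheres are complete and diffeomorphic to $\R^m$. They depend continuously on a normal vector in the $C^\infty_{\mathrm{loc}}$ topology, so they have uniformly bounded geometry. No non-trivial element of $\Gamma$ preserves a horosphere.
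\item On $T^1M$ the foliation $\Wu$ is minimal, the flow is topologically mixing, and periodic orbits are dense.
\item The intrinsic distance on $H$ satisfies $d\leq d_H\leq\frac{2}{\kappa_1}\sinh\frac{\kappa_1d}{2}$.
\item We have $\kappa_0\leq U\leq\kappa_1$ and $\frac{d}{dt}(X^t)^*h=2(X^t)^*U$. In the coordinates $(t,v)\mapsto\pi X^tv$, $v\in H$, the metric of $\tM$ is $dt^2+(X^t)^*h$.
\end{enumerate}

By (H4), $X^{-t}$ maps a ball of radius $e^{\kappa_0t}$ in $H$ into a unit ball, with Jacobian at least $e^{-m\kappa_1t}$. Hence horospheres have polynomial volume growth.

For a symmetric operator $S$ put $\sigma(S)=\frac12\bigl((\tr S)^2-\tr S^2\bigr)$. Let $R_v=R(\cdot,v)v$, and let $s(v)$ be the scalar curvature of the horosphere at $v$. The Riccati and Gauss equations read
\begin{equation}\label{eq:riccati-gauss}
 \dot U+U^2+R_v=0,\qquad s(v)=\Scal(\pi v)-2\Ric(v,v)+2\sigma(U(v)),
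\end{equation}
where the dot is the covariant derivative along the geodesic.

\begin{theorem}[Benoist--Foulon--Labourie \cite{BFL}, Besson--Courtois--Gallot \cite{BCG}]\label{thm:BFL}
If the stable and unstable bundles of the geodesic flow of a negatively curved manifold are $C^\infty$, then the manifold is locally symmetric.
\end{theorem}

\begin{theorem}[Journ\'e \cite{Journe}]\label{thm:journe}
Consider two transverse continuous foliations of complementary dimensions with uniformly $C^\infty$ leaves. A function which is uniformly $C^\infty$ along both is $C^\infty$.
\end{theorem}

\begin{theorem}[Abels \cite{Abels}]\label{thm:abels}
Let a connected Lie group $G$ act smoothly and properly on a manifold $H$, and let $K$ be a maximal compact subgroup. Then $H=G\times_KS$ for a $K$-invariant submanifold $S$ without boundary, and $H$ is diffeomorphic to $G/K\times S$.
\end{theorem}

We add three elementary lemmas.

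\begin{lemma}\label{lem:minimal}
An upper semicontinuous function $f\colon T^1M\to\R$ which is constant on each leaf of $\Wu$ is constant.
\end{lemma}

\begin{proof}
Each set $\{f\geq c\}$ is closed and saturated, so by (H2) it is empty or everything.
\end{proof}

The next lemma is the geometric form of non-integrability that we need. It says that two nearly tangent horospheres with different centers drift apart along the flow while staying nearly parallel.

\begin{lemma}\label{lem:drift}
Let $H$ and $H'$ be horospheres of $M$ with different centers.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The function $b_{H'}$ is unbounded on $H$.
\item For every $\eps>0$ there is $\eps'>0$, independent of $H$ and $H'$, with the following property. If the angle between $\nabla b_H$ and $\nabla b_{H'}$ is less than $\eps'$ at one point of $\Omega=\{x\in H:|b_{H'}(x)|\leq1\}$, then it is less than $\eps$ on all of $\Omega$.
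\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be the geodesic joining the centers, and let $\mu$ be the constant value of $b_H+b_{H'}$ on $\gamma$. The Gromov product of the centers at $x$ equals $\frac12(b_H(x)+b_{H'}(x)-\mu)$. It differs from $d(x,\gamma)$ by an amount bounded in terms of $\kappa_0$. Therefore
\[
 |b_{H'}(x)-\mu-2d(x,\gamma)|\leq C,\qquad x\in H.
\]
The function $b_H$ is proper on every closed tubular neighborhood of $\gamma$. So $d(\cdot,\gamma)$ is unbounded on $H$, which gives (a). On $\Omega$, the function $d(\cdot,\gamma)$ oscillates by at most $C+1$. By comparison with the two curvature bounds, the angle under which $\gamma$ is seen from $x$ tends to zero if and only if $d(x,\gamma)$ tends to infinity. This gives (b).
\end{proof}

If a diffeomorphism $\theta$ of a horosphere is $C^1$-close to the identity near $x$, we write $\theta=\exp Y_\theta$ there and put $|\theta|_x=|Y_\theta(x)|+|\nabla Y_\theta(x)|$.

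\begin{lemma}\label{lem:blowup}
Let $(H_j,x_j)\to(H,x)$ be pointed horospheres. Let $\theta_j$ be smooth diffeomorphisms of $H_j$ which tend to the identity in $C^1$ on balls of every fixed radius about $x_j$. Suppose that $r_j>0$, $r_j\to0$ and
\[
 |\theta_j|_{x_j}+\|\theta_j^*h-h\|_{C^1}=O(r_j).
\]
Then, along a subsequence, $Y_{\theta_j}/r_j$ converges in $C^1_{\mathrm{loc}}$ to a vector field $Y$ on $H$, and $(\theta_j^*h-h)/r_j$ converges locally uniformly to the Lie derivative $L_Yh$.
\end{lemma}

\begin{proof}
By (H1) we may work on increasing balls in $\R^m$, with $x_j=0$ and with metrics converging in $C^\infty_{\mathrm{loc}}$. Let $\Lambda$ and $\Lambda'$ be the Christoffel symbols of the metric of $H_j$ and of its pullback by $\theta=\theta_j$. Then
\[
 \partial_k\partial_l\theta^i=(\Lambda')^a_{kl}\,\partial_a\theta^i-(\Lambda^i_{ab}\circ\theta)\,\partial_k\theta^a\,\partial_l\theta^b.
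\]
So on each fixed ball $u_j=\theta_j-\mathrm{id}$ satisfies $|\partial^2u_j|\leq C(|u_j|+|\partial u_j|+r_j)$. Gronwall's inequality along radii gives $\|u_j\|_{C^2}=O(r_j)$ on that ball. Hence a subsequence of $u_j/r_j$ converges in $C^1_{\mathrm{loc}}$. Finally, on each ball $Y_{\theta_j}=u_j+O(r_j^2)$ in $C^1$, and $\theta_j^*h-h=L_{u_j}h+O(r_j^2)$ in $C^0$.
\end{proof}

If $L_Yh=0$ in this lemma, then $Y$ is smooth by elliptic regularity, so it is a Killing field.

\section{Horospheres of constant scalar curvature}
\label{sec:scalar}

This section concerns a single manifold and can be read on its own.

\begin{proposition}\label{prop:scalar}
If some horosphere of $M$ has constant scalar curvature, then $M$ is locally symmetric.
\end{proposition}

By minimality, the hypothesis says that $s$ is constant on $T^1M$.

Suppose first that $n=3$. A complete plane of constant curvature and polynomial growth is flat, so $s=0$. This case is known \cite{BCH2}, and we recall the argument. Integrating \eqref{eq:riccati-gauss} against the Liouville measure gives $\int\Ric(v,v)=-\int\tr U^2$. Since $\int\Scal=n\int\Ric(v,v)$, we get
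\[
 0=\int s=\int\bigl((\tr U)^2-m\tr U^2\bigr).
\]
Thus $U$ is everywhere a multiple of the identity. By the Riccati equation so is $R_v$, and $M$ has constant curvature by Schur's lemma.

For the rest of the section assume $m\geq3$. By the Gauss equation,
\begin{equation}\label{eq:c}
 c(v):=\sigma(U(v))\quad\text{is positive and }C^\infty,\qquad c(-v)=c(v).
\end{equation}
We will deduce that $U$ is $C^\infty$.

\subsection{An invariant family of varieties}

Let $\mathcal J_v=v^\perp\oplus v^\perp$ be the space of initial data of Jacobi fields perpendicular to $v$, with the symplectic form
\[
 \omega\bigl((\xi,\xi'),(\zeta,\zeta')\bigr)=\langle\xi,\zeta'\rangle-\langle\xi',\zeta\rangle.
\]
The Jacobi equation defines symplectic maps $\Psi^t\colon\mathcal J_v\to\mathcal J_{X^tv}$. Put
\[
 U^-(v)=U(-v),\qquad Q=U+U^-.
\]
The unstable and stable spaces $E^u$ and $E^s$ are the graphs of $U$ and $-U^-$. We identify $E^u$ with $v^\perp$ by the first coordinate and write $J_t=\Psi^t|_{E^u}$.

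Record $m$ vectors of $\mathcal J_v$ by two $m\times m$ matrices $A$ and $B$, whose columns are their first and second coordinates in an orthonormal basis. Define
\[
 \alpha_v(A,B)=\bigl(\text{coefficient of $z^2$ in }\det(A+zB)\bigr)-c(v)\det A.
\]
This is an alternating $m$-form on $\mathcal J_v$. It is well defined up to sign and depends smoothly on $v$. It vanishes on the graph of a symmetric operator $S$ exactly when $\sigma(S)=c(v)$.

Let $\mathcal L_v$ be the linear span of the forms $(\Psi^t)^*\alpha_{X^tv}$, $t\in\R$. Let $\mathcal E_v$ be the set of Lagrangian subspaces of $\mathcal J_v$ on which all forms in $\mathcal L_v$ vanish. It is a real algebraic set which contains $E^u$, and $\Psi^t\mathcal E_v=\mathcal E_{X^tv}$.

A Lagrangian $L$ transverse to $E^s$ is the graph of a linear map $T\colon E^u\to E^s$. Let $D_L$ be the symmetric operator on $v^\perp$ representing the symmetric form $\omega(\cdot,T\cdot)$ on $E^u$. It vanishes only for $L=E^u$.

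\begin{lemma}\label{lem:signature}
Let $L\in\mathcal E_v$ be transverse to $E^s$ and different from $E^u$. Then $D_L$ is invertible and has at most one positive eigenvalue, counted with multiplicity.
\end{lemma}

\begin{proof}
If $T(\xi,U\xi)=(\zeta,-U^-\zeta)$, then $D_L\xi=-Q\zeta$. So $L$ is spanned by the columns of
\[
 A=I-Q^{-1}D_L,\qquad B=Q-U^-A.
\]
The operator attached to $\Psi^tL$ is $(J_t^{-1})^*D_LJ_t^{-1}$. Put
\[
 N_t=Q^{-1/2}(J_t^{-1})^*D_LJ_t^{-1}Q^{-1/2},
\]
with $Q$ evaluated at $X^tv$. The rank and signature of $N_t$ are those of $D_L$. By (H4), $N_t\to0$ as $t\to+\infty$. By (H4) and the min-max principle, all non-zero eigenvalues of $N_t$ tend to infinity in absolute value as $t\to-\infty$.

Call $t$ \emph{focal} of multiplicity $k\geq1$ if $\dim\ker(I-N_t)=k$. Equivalently, the Jacobi fields in $L$ which vanish at time $t$ form a space of dimension $k$. At a non-focal time, $\Psi^tL$ is the graph of
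\begin{equation}\label{eq:S}
 S_t=Q^{1/2}(I-N_t)^{-1}Q^{1/2}-U^-,\qquad\text{and}\qquad\sigma(S_t)=c(X^tv)>0.
\end{equation}
In particular $\tr S_t\neq0$.

As for any Lagrangian family of Jacobi fields, focal times are isolated, and near a focal time $t_0$ of multiplicity $k$ we have
\[
 S_t=(t-t_0)^{-1}\Pi+O(1)
\]
in a parallel frame. Here $\Pi$ is the orthogonal projection onto the $k$-dimensional space of derivatives of the fields which vanish at $t_0$. Since $\sigma(S_t)$ is bounded and $\sigma(\Pi)=\binom k2$, we get $k=1$. Between two consecutive focal times $\tr S_t$ would pass from $+\infty$ to $-\infty$, and so would vanish. Hence there is at most one focal time, and it is simple. On the other hand, each positive eigenvalue of $N_t$ takes the value $1$ at some time. So there is at most one positive eigenvalue.

Now suppose that $D_L$ has rank $r$ with $0<r<m$. Choose $t_j\to-\infty$ so that $X^{t_j}v\to w$ and $(I-N_{t_j})^{-1}$ converges. The limit is an orthogonal projection $\Pi_0$ of rank $m-r$. By \eqref{eq:S} and \eqref{eq:c}, the operator $S=Q^{1/2}\Pi_0Q^{1/2}-U^-$ at $w$ satisfies
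\begin{equation}\label{eq:three}
 \sigma(S)=\sigma(U)=\sigma(U^-)>0.
\end{equation}
Both $U-S$ and $U^-+S$ are positive semidefinite and non-zero.

If $\sigma(S')>0$ and $\tr S'>0$, then $\tr S'>\|S'\|$. So for every non-zero positive semidefinite $P$,
\[
 \sigma(S'+P)=\sigma(S')+\tr\bigl(((\tr S')I-S')P\bigr)+\sigma(P)>\sigma(S').
\]
If $\tr S>0$, apply this to $S'=S$ and $P=U-S$. If $\tr S<0$, apply it to $S'=-S$ and $P=U^-+S$. Both cases contradict \eqref{eq:three}.
\end{proof}

The set $\mathcal E_v$ may have positive dimension at $E^u$. In the complex hyperbolic plane, for instance, the tubes around a totally geodesic real plane have the same scalar curvature as the horospheres. We therefore locate $E^u$ by means of the symmetries of $\mathcal E_v$.

Let $\mathcal G_v$ be the stabilizer of $\mathcal E_v$ in the symplectic group of $\mathcal J_v$. It is a closed semialgebraic subgroup, so it has finitely many components. Denote its identity component by $\mathcal G_v^0$.

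\begin{lemma}\label{lem:isolated}
If $v$ is periodic, then $E^u$ is an isolated point of the set of Lagrangians fixed by $\mathcal G_v^0$.
\end{lemma}

\begin{proof}
We first show that an element $a\in\mathcal G_v$ which preserves $E^s$ also preserves $E^u$. The Lagrangians $L=aE^u$ and $L'=a^{-1}E^u$ belong to $\mathcal E_v$ and are transverse to $E^s$. Let them be the graphs of $T$ and $T'$. For $x\in E^u$ write $ax=Ax+TAx$, where $A$ is an automorphism of $E^u$. Then $a^{-1}Ax=x-a^{-1}TAx$, so $T'=-a^{-1}TA$. Consequently
\[
 \omega(x,T'x)=-\omega(ax,TAx)=-\omega(Ax,TAx).
\]
Thus $D_L$ and $D_{L'}$ have opposite signatures. If $L\neq E^u$, then by Lemma~\ref{lem:signature} the operator $D_L$ has at least $m-1\geq2$ negative eigenvalues. Then $D_{L'}$ has at least two positive eigenvalues, which the same lemma forbids. So $aE^u=E^u$.

Let $P\in\mathcal G_v$ be the map $\Psi^t$ over one period. The Lie algebra of $\mathcal G_v$ splits as $\mathfrak g_{<}\oplus\mathfrak g_{\geq}$, according to whether the eigenvalues of $\operatorname{Ad}P$ have modulus less than $1$ or at least $1$. Over $\mathbb C$, a generalized $\mu$-eigenvector of $\operatorname{Ad}P$ maps the generalized $\nu$-eigenspace of $P$ into the generalized $\mu\nu$-eigenspace. Hence $\mathfrak g_\geq$ preserves $E^u$, and $\mathfrak g_<$ preserves $E^s$. By the first paragraph, applied to one-parameter subgroups, $\mathfrak g_<$ preserves $E^u$ too. So $\mathcal G_v^0$ fixes $E^u$.

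Finally, $P^k\in\mathcal G^0_v$ for some $k\geq1$, and $E^u$ is an attracting fixed point of $P^k$. Hence it is isolated.
\end{proof}

\subsection{Smoothness of the Anosov splitting}

\begin{lemma}\label{lem:open}
The tensor $U$ is $C^\infty$ on a non-empty open subset of $T^1M$.
\end{lemma}

\begin{proof}
Near a point where $\dim\mathcal L_v$ is maximal, $\mathcal L_v$ has a basis of forms $(\Psi^{t_i})^*\alpha_{X^{t_i}v}$ with fixed times $t_i$. Choose a smooth orthonormal frame of $v^\perp$ there. Then $v\mapsto\mathcal L_v$ becomes a smooth map to a Grassmannian $\mathrm{Gr}$ of subspaces of $\bigwedge^m(\R^{2m})^*$.

Every $\mathcal L\in\mathrm{Gr}$ defines a set of Lagrangians and its stabilizer, as above. Let $\mathcal S$ be the set of pairs $(\mathcal L,L)$ such that $L$ is isolated among the Lagrangians fixed by the identity component of this stabilizer. The identity component fixes a Lagrangian if and only if all elements close enough to the identity do. So $\mathcal S$ is defined by a first-order formula, and it is semialgebraic by the Tarski--Seidenberg theorem. Its fibers over $\mathrm{Gr}$ are discrete and semialgebraic, hence finite. By cell decomposition \cite[Chapters~2 and~9]{BCR}, $\mathrm{Gr}$ has a finite partition into smooth semialgebraic submanifolds, over each of which $\mathcal S$ is a finite disjoint union of graphs of smooth maps.

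The preimages of these submanifolds under $v\mapsto\mathcal L_v$ are locally closed and finite in number. So one of them contains a non-empty open set. Over this set we obtain finitely many disjoint smooth Lagrangian subbundles. By Lemma~\ref{lem:isolated}, $E^u$ agrees with one of them at every periodic point. Since periodic points are dense and $E^u$ is continuous, $E^u$ locally coincides with one of them.
\end{proof}

The last step is a high-derivative estimate of a kind familiar from bootstrap arguments such as \cite{dlL}.

\begin{lemma}\label{lem:global}
The tensor $U$ is $C^\infty$ on $T^1M$.
\end{lemma}

\begin{proof}
Both $U$ and $-U^-$ solve the Riccati equation, so $\dot Q+UQ+QU=Q^2$. Together with $\dot J_t=UJ_t$ this gives $\frac d{dt}(J_t^*QJ_t)=J_t^*Q^2J_t$. Regard $V=Q^{-1}$ as a contravariant $2$-tensor along $\Wu$. Inverting the last identity gives $\frac{d}{dt}(X^t)^*V=-(X^t)^*h^{-1}$. Hence
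\begin{equation}\label{eq:V}
 V=(X^1)_*V-\int_0^1(X^t)_*h^{-1}\,dt.
\end{equation}
The integral is uniformly $C^\infty$ along $\Wu$, and $V$ is continuous.

By Lemma~\ref{lem:open}, $U^-$ is smooth on a non-empty open set $O$. Choose a small $r>0$ and a non-empty open set $O'$ such that the closed unstable balls $\Wu_r(v)$, $v\in O'$, lie in a compact subset of $O$. When $V$ is smooth on $\Wu_r(v)$, let $n_k(v)$ be the supremum of $|\nabla^kV|$ on this ball, where $\nabla$ is the leafwise covariant derivative. Each $n_k$ is bounded on $O'$.

The map $X^{-1}$ sends $\Wu_r(v)$ into $\Wu_r(X^{-1}v)$. If $V$ is smooth on the second ball, then by \eqref{eq:V} it is smooth on the first, and
\[
 n_k(v)\leq e^{2\kappa_1-k\kappa_0}\,n_k(X^{-1}v)+C_k\Bigl(1+\sum_{i<k}n_i(X^{-1}v)\Bigr).
\]
Take any $k$ with $e^{2\kappa_1-k\kappa_0}\leq\frac14$. The interpolation inequalities $n_i\leq\eps n_k+C_{k,\eps}n_0$, $i<k$, hold uniformly by (H1), and $n_0$ is bounded. Therefore
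\[
 n_k(v)\leq\tfrac12n_k(X^{-1}v)+C_k'.
\]
It follows that $n_k(v)\leq2C_k'$ whenever $X^{-j}v\in O'$ for infinitely many integers $j>0$. Such $v$ are dense, by mixing and Baire's theorem. By continuity of $V$ and the Arzel\`a--Ascoli theorem, $V$ is uniformly $C^\infty$ along all leaves of $\Wu$.

Hence $U^-=V^{-1}-U$ is uniformly $C^\infty$ along $\Wu$. It is also uniformly $C^\infty$ along weak stable leaves, where it is the Hessian of a Busemann function. By Theorem~\ref{thm:journe}, $U^-$ is smooth, and so is $U$.
\end{proof}

Thus $E^u$ and $E^s$ are smooth, and Theorem~\ref{thm:BFL} completes the proof of Proposition~\ref{prop:scalar}.

\section{Proofs of Theorems~\ref{thm:intrinsic} and~\ref{thm:symmetric}}
\label{sec:proofs}

We first study isometries between horospheres of one manifold $M$. We show that, unless $M$ is locally symmetric, an isometry which is close to the identity at one frame is the identity. For two manifolds, this makes the space of isometries between horospheres a common finite cover of the unit tangent bundles. The cover gives an equivalence of the strong unstable foliations, and the conjugacy follows.

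\subsection{Isometry groups of horospheres}

Let $F$ be the orthonormal frame bundle of $\tM$, with the distance $d$ of its natural Riemannian metric. We normalize so that parallel transport over a length $t$, or rotation by an angle $t$ in a plane, moves a frame by at most $t$.

For a horosphere $H$, let $F_H\subset F$ consist of the frames whose first vector is an outer normal of $H$. Each $p\in F$ lies in exactly one $F_H$, and we write $H=H(p)$. The set $F_H$ is the orthonormal frame bundle of $H$. It has its own natural metric, which is preserved by isometries of horospheres. By (H1) and (H3), this metric is uniformly comparable with $d$ at small scales.

Write $p\sim q$ if an isometry $H(p)\to H(q)$ takes $p$ to $q$. This equivalence relation is closed, by (H1) and the Arzel\`a--Ascoli theorem. Also $p\sim\gamma p$ for $\gamma\in\Gamma$. The isometry group of $H$ acts freely and properly on $F_H$. Let $G_H$ be its identity component, and abbreviate $G_{H(p)}p$ to $Gp$.

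\begin{lemma}\label{lem:groups}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $p_j\to p$ and $q\in Gp$, then there are $q_j\in Gp_j$ with $q_j\to q$.
\item There is $\eps_0>0$ such that $p\sim q$, $H(p)=H(q)$ and $d(p,q)\leq\eps_0$ imply $q\in Gp$.
\end{enumerate}
\end{lemma}

\begin{proof}
A Killing field of $H(p)$ is determined by the value at $p$ of its lift to $F_{H(p)}$. These values form the space $\mathfrak k_p=T_p(Gp)$. The $1$-jet of a Killing field satisfies a linear ordinary differential equation along curves. So if the values at $p_j\to p$ converge, then the fields converge in $C^\infty_{\mathrm{loc}}$ to a Killing field of $H(p)$.

It follows that $\dim G_H$ is upper semicontinuous on $T^1M$. By Lemma~\ref{lem:minimal} it is constant. Hence $\mathfrak k_p$ is continuous in $p$, and every Killing field of $H(p)$ is a limit of Killing fields of $H(p_j)$. An element of $G_{H(p)}$ is a finite product of time-one maps of Killing fields. This proves (a).

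For (b) we argue as in Cartan's closed subgroup theorem. Suppose it fails. After translating by $\Gamma$, we find $p_j\to p$ and isometries $\theta_j\notin G_{H(p_j)}$ of $H(p_j)$ with $\theta_jp_j\to p$. Let $r_j>0$ be the distance in $F_{H(p_j)}$ between the closed orbits $Gp_j$ and $G\theta_jp_j$. Then $r_j\to0$.

Multiply $\theta_j$ by an element of $G_{H(p_j)}$ so that this distance is attained between $p_j$ and $\theta_jp_j$. The initial unit vector $\xi_j$ of the minimizing geodesic is then orthogonal to $\mathfrak k_{p_j}$. By Lemma~\ref{lem:blowup}, a subsequence of $Y_{\theta_j}/r_j$ converges in $C^1_{\mathrm{loc}}$ to a Killing field of $H(p)$. Along it, $\xi_j$ converges to the value at $p$ of the lift of this field. The limit is a unit vector which lies in $\mathfrak k_p$ and is orthogonal to $\mathfrak k_p$, a contradiction.
\end{proof}

\subsection{The displacement of an isometry}

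Let $\phi\colon H\to H'$ be an isometry between horospheres of $M$. For $x\in H$ choose $p\in F_H$ over $x$, and put
\[
 \Delta_\phi(x)=d\bigl(p,\phi(Gp)\bigr),\qquad \delta(x)=d(p,F_{H'}).
\]
These functions do not depend on the choice of $p$, and they are continuous on $H$. The first measures the displacement of $\phi$ modulo $G_H$. The second measures the separation of the two leaves. Rotating $p$ and then transporting it along a gradient line of $b_{H'}$ gives
\begin{equation}\label{eq:delta}
 \delta(x)\leq\angle\bigl(\nabla b_H(x),\nabla b_{H'}(x)\bigr)+|b_{H'}(x)|.
\end{equation}

\begin{lemma}\label{lem:continuation}
There is $\eta\in(0,1)$, depending only on $M$, with the following property. If $\delta\leq\eta$ on a connected subset of $H$, and $\Delta_\phi\leq\eps_0/2$ at one of its points, then $\Delta_\phi\leq\eps_0/2$ on the whole subset.
\end{lemma}

\begin{proof}
It suffices to find $\eta$ such that $\delta(x)\leq\eta$ excludes $\eps_0/2<\Delta_\phi(x)\leq\eps_0$. If there is none, we obtain frames $p_j\sim q_j$ with
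\[
 d(p_j,q_j)\leq\eps_0,\qquad d(p_j,Gq_j)>\eps_0/2,\qquad d(p_j,F_{H(q_j)})\to0.
\]
Translate by $\Gamma$ and pass to a subsequence so that $p_j\to p$ and $q_j\to q$. Then $p\sim q$, and the last condition gives $H(p)=H(q)$. By Lemma~\ref{lem:groups}(b), $p\in Gq$. By Lemma~\ref{lem:groups}(a), $d(p_j,Gq_j)\to0$, a contradiction.
\end{proof}

We call $\sim$ \emph{transversally discrete} if there is $\eps_1>0$ such that $p\sim q$ and $d(p,q)\leq\eps_1$ imply $H(p)=H(q)$.

\begin{lemma}\label{lem:nondiscrete}
If $\sim$ is not transversally discrete, then some horosphere of $M$ is homogeneous.
\end{lemma}

\begin{proof}
We claim that there are an isometry $\phi\colon H\to H^t$ and a point $y\in H$ with
\begin{equation}\label{eq:centered}
 0<|t|\leq\eta,\qquad\Delta_\phi(y)\leq\eps_0/2.
\end{equation}
By assumption there are isometries $\phi_j\colon H_j\to H_j'\neq H_j$ and frames $p_j\in F_{H_j}$, over points $x_j$, with $d(p_j,\phi_jp_j)\to0$. Both terms on the right of \eqref{eq:delta} tend to zero at $x_j$. If $H_j$ and $H_j'$ have the same center for infinitely many $j$, then \eqref{eq:centered} holds for one of the $\phi_j$.

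Otherwise, Lemma~\ref{lem:drift}(a) gives for large $j$ a path in $H_j$ from $x_j$ to a point $y_j$ such that $|b_{H_j'}|\leq\eta/2$ on the path, with equality at $y_j$. By Lemma~\ref{lem:drift}(b), the angle in \eqref{eq:delta} tends to zero uniformly on these paths. So $\delta\leq\eta$ on them for large $j$, and Lemma~\ref{lem:continuation} gives $\Delta_{\phi_j}(y_j)\leq\eps_0/2$. Thus there are equivalent frames $p_j'\in F_{H_j}$, over $y_j$, and $q_j'\in F_{H_j'}$ at distance at most $\eps_0/2$.

Translate by $\Gamma$ and pass to limits $p'\sim q'$. Since the angles at $y_j$ tend to zero, $H(p')$ and $H(q')$ have the same center. Their distance is $\eta/2$. This proves \eqref{eq:centered}.

For the pair $H,H^t$ we have $\delta\leq|t|\leq\eta$ everywhere. So Lemma~\ref{lem:continuation} gives $\Delta_\phi\leq\eps_0/2$ on all of $H$. Consider the diffeomorphism $\theta=\phi^{-1}\circ X^t$ of $H$ and the pseudo-distance $\bar d(x,x')=d_H(G_Hx,G_Hx')$. By (H3) there is $C$ with $\bar d(\theta x,x)\leq C$ for all $x$. The same then holds for $\theta^{-1}$. By (H4), one of $\theta^{\pm1}$ has Lipschitz constant $\ell<1$. Hence
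\[
 \bar d(x,x')\leq\ell\,d_H(x,x')+2C.
\]
Minimizing over the orbit of $x'$ gives $\bar d\leq2C/(1-\ell)$. So $G_H$ acts cocompactly on $H$.

The manifold $S$ of Theorem~\ref{thm:abels} is therefore compact. It has no boundary, and it is contractible because $H$ is. So $S$ is a point, and $G_H$ is transitive.
\end{proof}

\begin{lemma}\label{lem:discrete}
If $\sim$ is transversally discrete, then $G_H$ is trivial for every $H$.
\end{lemma}

\begin{proof}
Cover $\Gamma\backslash F$ by $N$ sets of diameter less than $\eps_1$. Let $p\in F_H$, and suppose that $q,q'\in Gp$ project into the same set. Then $d(q,\gamma q')\leq\eps_1$ for some $\gamma\in\Gamma$. Since $q\sim\gamma q'$, we get $\gamma H=H$, so $\gamma$ is trivial by (H1). Thus the connected set $Gp$ is covered by $N$ sets of diameter at most $\eps_1$, and its diameter is at most $N\eps_1$. It follows that $G_H$ is compact. By (H3), its orbits in $H$ have uniformly bounded intrinsic diameter.

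We finish with the degree argument behind Newman's theorem \cite{Newman}. If $G_H$ is non-trivial, it contains an element of order two. Conjugate it by $X^{-T}$ to an involution $\iota$ of $H^{-T}$. For large $T$, the map $\iota$ moves every point by less than half the injectivity radius.

Let $\mu(x)$ be the midpoint of $x$ and $\iota x$. The map $\mu$ is smooth and properly homotopic to the identity, so every regular value has an odd number of preimages. The fixed set of $\iota$ has measure zero, so some regular value lies outside it. Since $\mu\circ\iota=\mu$, and $\mu$ is the identity on the fixed set, $\iota$ acts freely on the preimage of this value. The number of preimages is then even, a contradiction.
\end{proof}

\begin{proposition}\label{prop:separated}
Suppose that $M$ is not locally symmetric. Then no horosphere of $M$ has a non-zero Killing field, and there is $\eps>0$ such that $p\sim q$ and $d(p,q)<\eps$ imply $p=q$.
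\end{proposition}

\begin{proof}
By Proposition~\ref{prop:scalar}, no horosphere is homogeneous. So $\sim$ is transversally discrete by Lemma~\ref{lem:nondiscrete}, and all $G_H$ are trivial by Lemma~\ref{lem:discrete}. By Lemma~\ref{lem:groups}(b) we can take $\eps=\min\{\eps_0,\eps_1\}$.
\end{proof}

This also proves Theorem~\ref{thm:symmetric}. Horospheres of a symmetric space are homogeneous, so (i) implies (ii) and (iii). The converse implications are Propositions~\ref{prop:scalar} and~\ref{prop:separated}.

\subsection{From one leaf to an equivalence of foliations}

\begin{proposition}\label{prop:cover}
Suppose that neither $M_1$ nor $M_2$ is locally symmetric, and let $\phi\colon H_1\to H_2$ be an isometry of horospheres. Then there are finite covers $M_i'=\Gamma_i'\backslash\tM_i$ and a homeomorphism $\varphi\colon T^1M_1'\to T^1M_2'$ which maps each strong unstable leaf isometrically onto a strong unstable leaf. Its leafwise derivative is continuous, and it has a lift $\widetilde\varphi\colon T^1\tM_1\to T^1\tM_2$ which restricts to $\ph_{}$ on $H_1$.
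\end{proposition}

\begin{proof}
Let $FM_i$ be the orthonormal frame bundle of $M_i$. Let $\widehat Z\subset FM_1\times FM_2$ consist of the pairs of frames whose lifts are related by an isometry of horospheres. This set is compact and non-empty. Two points in a fiber of $\widehat Z\to FM_1$ are equivalent frames of $M_2$. So, by Proposition~\ref{prop:separated}, every fiber is $\eps$-separated.

Fix $p\in FM_1$. If $p'$ is close to $p$, each point of the fiber over $p'$ lies within $\eps/3$ of a point of the fiber over $p$. Different points correspond to different points in this way. Hence the cardinality of the fiber is upper semicontinuous.

If $p$ lifts to $F_H$, this cardinality is the number of isometries from $H$ onto horospheres of $M_2$, counted modulo $\Gamma_2$. So it depends only on $H$, and it is constant by Lemma~\ref{lem:minimal}. The correspondence between nearby fibers is therefore bijective, and $\widehat Z\to FM_1$ is a finite covering. By symmetry, so is $\widehat Z\to FM_2$.

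The group $O(m)$ acts diagonally on the last $m$ vectors of the two frames. The quotient $Z=\widehat Z/O(m)$ is the space of linear isometries $v_1^\perp\to v_2^\perp$, $v_i\in T^1M_i$, which are derivatives of isometries of leaves. It is a finite cover of both $T^1M_1$ and $T^1M_2$. Let $Z_0$ be the component containing the derivatives of $\phi$.

Since $n\geq3$, we have $\pi_1(T^1M_i)=\pi_1(M_i)$. So $Z_0$ is identified with $T^1M_i'$ for a finite cover $M_i'$ of $M_i$. Let $\varphi$ be the composition of the two identifications. The derivatives of an isometry of leaves form a continuous lift to $Z$ of both its source and its target. By uniqueness of lifts, $\varphi$ coincides with this isometry on the lifted leaf. Its leafwise derivative at $z\in Z_0$ is $z$ itself, so it is continuous. Choosing the base points of the coverings at $v\in H_1$, at $\phi(v)$ and at $D_v\phi\in Z_0$ gives the required lift.
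\end{proof}

\subsection{The conjugacy}
\label{sec:correcting}

We are now in the setting of \cite[Addendum~2]{Gogolev}. We include the short argument, because the first assertion below is needed later.

\begin{proposition}\label{prop:conjugacy}
Let $\varphi$ be as in Proposition~\ref{prop:cover}. There is $\lambda>0$ such that the flow
\[
 \widehat X^t=\widetilde\varphi^{-1}\circ X_2^{\lambda t}\circ\widetilde\varphi
\]
maps every horosphere $H$ of $M_1$ onto $H^t$. Moreover, there is a homeomorphism $\psi\colon T^1M_1'\to T^1M_2'$ with $\psi\circ X_1^t=X_2^{\lambda t}\circ\psi$.
\end{proposition}

\begin{proof}
The map $f^t=\widetilde\varphi^{-1}\circ X_2^t\circ\widetilde\varphi$ commutes with $\Gamma_1'$, so its displacement is bounded. It takes a horosphere $H$ onto a horosphere $H'$, and $b_{H'}$ is bounded on $H$. By Lemma~\ref{lem:drift}(a), $H'=H^\tau$, where $\tau=b_H(\pi f^tv)$ for any $v\in H$. This is a continuous function on $T^1M_1'$ which is constant on leaves. By Lemma~\ref{lem:minimal} it depends only on $t$. It is continuous and additive in $t$, so $\tau=\tau_1t$.

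Suppose that $\tau_1\leq0$. Since $\varphi$ is isometric on leaves, $X_1^{-\tau_1}\circ f^1$ is then a uniformly expanding diffeomorphism of $H$ with bounded displacement. This is impossible, since $H$ has infinite diameter. So $\tau_1>0$, and we put $\lambda=1/\tau_1$.

Define the correcting maps $\psi_T=X_2^{-\lambda T}\circ\varphi\circ X_1^T$. For $0\leq t\leq1$, the points $\psi_t(w)$ and $\varphi(w)$ lie on one leaf. Their leafwise distance is uniformly bounded, by (H3). Taking $w=X_1^Tv$ and applying $X_2^{-\lambda T}$ gives
\[
 d\bigl(\psi_{T+t}(v),\psi_T(v)\bigr)\leq Ce^{-\chi T},\qquad T\geq0,
\]
for some $\chi>0$. So $\psi_T$ converges uniformly as $T\to\infty$. Exchanging the two manifolds shows that $\psi_T^{-1}$ converges uniformly too. Hence the limit $\psi$ is a homeomorphism. It remains to pass to the limit in $\psi_T\circ X_1^t=X_2^{\lambda t}\circ\psi_{T+t}$.
\end{proof}

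\subsection{Proof of Theorem~\ref{thm:intrinsic}}
\label{sec:intrinsic-proof}

By Theorem~\ref{thm:symmetric}, either both manifolds are locally symmetric or neither is. If neither is, Propositions~\ref{prop:cover} and~\ref{prop:conjugacy} give the covers and the conjugacy. Since $n\geq3$, the conjugacy induces an isomorphism $\pi_1(M_1')\to\pi_1(M_2')$. It matches the closed geodesics in corresponding classes and multiplies their lengths by $\lambda$.

Now let $\tM$ be the hyperbolic space over a division algebra of real dimension $e\in\{2,4,8\}$, scaled to have curvature in $[-4\kappa^2,-\kappa^2]$. Its horospheres are groups of Heisenberg type. Their Ricci operator equals $(n-e)\kappa^2$ on the center, which has dimension $e-1$, and equals $-2(e-1)\kappa^2$ on the orthogonal complement. The operator $U$ equals $2\kappa$ and $\kappa$ on these two subspaces. So $h$ is not flat, and it determines $e$, $\kappa$ and $U$. This gives alternative (i).

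\section{Proof of Theorem~\ref{thm:congruence}}
\label{sec:congruence}

Let $\phi\colon H_1\to H_2$ be a congruence. Extend it to a diffeomorphism $\Phi\colon\tM_1\to\tM_2$ by
\[
 \Phi(\pi X_1^tv)=\pi X_2^t\phi(v),\qquad v\in H_1,\ t\in\R.
\]
By (H4), $\Phi$ is an isometry provided that
\begin{equation}\label{eq:all-t}
 \phi^*(X_2^t)^*h_2=(X_1^t)^*h_1\qquad\text{for all }t.
\end{equation}
In a symmetric space $U$ is parallel along geodesics, so $(X^t)^*h=h(e^{2tU}\cdot,\cdot)$. Thus \eqref{eq:all-t} holds if both manifolds are locally symmetric. By Theorem~\ref{thm:symmetric} we may assume that neither is. We will show that the map $\varphi$ of Proposition~\ref{prop:cover} is already a conjugacy.

\subsection{The defect of the equivalence}

In this subsection $\phi$ need only be an isometry. We work on $T^1M_1'$, and we write $h$ for $h_1=\varphi^*h_2$ and $U_2$ for $\varphi^*U_2$. With $\lambda$ and $\widehat X^t$ as in Proposition~\ref{prop:conjugacy}, put
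\[
 \theta_t=X_1^{-t}\circ\widehat X^t.
\]
This map restricts to a smooth diffeomorphism of each leaf. Since $\varphi$ and its leafwise derivative are continuous, (H3) shows that $\theta_t$ tends to the identity as $t\to0$, uniformly in the leafwise $C^1$ topology. For small $t$ let
\[
 d_t=\sup_v|\theta_t|_v,\qquad e_t=\|\theta_t^*h-h\|_{C^1},
\]
where the norm is the supremum of the $C^1$ norms over all leaves.

\begin{lemma}\label{lem:defect}
As $t\to0$,
\begin{equation}\label{eq:expansion}
 \theta_t^*h=h+2t(\lambda U_2-U_1)+o(t)
\end{equation}
in this norm. Moreover, there is $C$ such that $d_t\leq Ce_t$ for all small $t$.
\end{lemma}

\begin{proof}
Applying (H4) to each manifold gives, in the leafwise $C^1$ norm,
\[
 (X_1^{-t})^*h=h-2tU_1+O(t^2),\qquad(\widehat X^t)^*h=h+2\lambda tU_2+O(t^2).
\]
The tensor $\varphi_*U_1$ and its leafwise covariant derivative $\varphi_*\nabla U_1$ are continuous on $T^1M_2'$. Hence $(\widehat X^t)^*U_1\to U_1$ in the same norm. Pulling back the first expansion by $\widehat X^t$ gives \eqref{eq:expansion}.

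If the second assertion fails, there are $t_j\to0$ with $d_{t_j}>0$ and $e_{t_j}/d_{t_j}\to0$. Choose $v_j$ with $|\theta_{t_j}|_{v_j}\geq d_{t_j}/2$, and pass to a subsequence so that $v_j$ converges. Lemma~\ref{lem:blowup} with $r_j=d_{t_j}$ produces a Killing field with non-zero $1$-jet on the limit leaf. This contradicts Proposition~\ref{prop:separated}.
\end{proof}

\subsection{Vanishing of the defect}

Since $\phi$ is a congruence, $U_1=U_2$ on one leaf. By minimality and continuity, $U_1=U_2$ everywhere. If $\lambda\neq1$, then \eqref{eq:expansion} shows that for small $t\neq0$ one of $\theta_t^{\pm1}$ uniformly expands every leaf. This is impossible, because its displacement is bounded. So $\lambda=1$, and Lemma~\ref{lem:defect} gives $d_t=o(t)$.

Fix $v$ and $t$, and let $\tau=t/N$ for a large integer $N$. The points $\widehat X^{k\tau}v$ and $X_1^{k\tau}v$ lie on one leaf; let $a_k$ be their leafwise distance. Since $\widehat X^\tau=X_1^\tau\circ\theta_\tau$, we have $a_{k+1}\leq e^{\kappa_1|\tau|}(a_k+d_\tau)$, where $\kappa_1$ refers to $M_1$. Therefore
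\[
 a_N\leq Ne^{\kappa_1|t|}d_{t/N}\longrightarrow0,\qquad N\to\infty.
\]
Hence $\widehat X^t=X_1^t$, that is, $\widetilde\varphi\circ X_1^t=X_2^t\circ\widetilde\varphi$. As $\widetilde\varphi$ is isometric on all leaves and equals $\phi$ on $H_1$, this proves \eqref{eq:all-t}. So $\Phi$ is an isometry.

It remains to see that $\Phi$ descends. The map $\widetilde\varphi$ is equivariant for an isomorphism $\rho\colon\Gamma_1'\to\Gamma_2'$, and $\Phi(x)=\pi\widetilde\varphi(\nabla b_{H_1}(x))$. For $\gamma\in\Gamma_1'$, both $\Phi(\gamma x)$ and $\rho(\gamma)\Phi(x)$ lie in $\pi\widetilde\varphi(T^1_{\gamma x}\tM_1)$. These sets have uniformly bounded diameter, by cocompactness. So the isometries $\Phi\circ\gamma$ and $\rho(\gamma)\circ\Phi$ are at bounded distance, and in negative curvature they must coincide. Thus $\Phi$ descends to an isometry $M_1'\to M_2'$, and Theorem~\ref{thm:congruence} is proved.

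\section{Application to Einstein manifolds}
\label{sec:einstein}

The integration by parts below is of the type used for the uniqueness of convex surfaces with a given metric, and for the thin sandwich problem in general relativity \cite{BO}.

\begin{proof}[Proof of Corollary~\ref{cor:einstein}]
By Theorem~\ref{thm:congruence}, it suffices to show that the given isometry is a congruence. In the locally symmetric case this follows from Section~\ref{sec:intrinsic-proof}, or from the equality of the Einstein constants if the curvature is constant.

Otherwise we use the notation of Lemma~\ref{lem:defect}, which gives $d_t+e_t=O(|t|)$. Fix a leaf $H$ and apply Lemma~\ref{lem:blowup} to $\theta_{1/j}$ with $r_j=1/j$. We obtain a bounded $C^1$ vector field $Y$ on $H$ such that
\[
 L_Yh=2(\lambda U_2-U_1).
\]
Put $E=U_1-U_2$, and denote the polarization of $\sigma$ by $\sigma(\cdot,\cdot)$. The Einstein constants agree, so the Gauss equation gives $\sigma(U_1)=\sigma(U_2)$. Equivalently, $\sigma(E,U_1+U_2)=0$. The form $\sigma$ is positive on multiples of the identity and negative definite on traceless operators, so it is Lorentzian. Since $\sigma(U_1+U_2)>0$, the continuous function $f=-\sigma(E)$ on $T^1M_1'$ is non-negative and vanishes only where $E=0$.

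In an Einstein manifold, the contracted Codazzi equation says that $(\tr U_i)I-U_i$ is divergence free. So the bounded vector field $\Xi=((\tr E)I-E)Y$ satisfies
\[
 \dv\Xi=2\sigma(E,\lambda U_2-U_1)=(1+\lambda)f.
\]
Here we used $2(\lambda U_2-U_1)=(\lambda-1)(U_1+U_2)-(\lambda+1)E$.

Fix $x_0\in H$, and for $0<\eps\leq1$ let $\chi=e^{-\eps d_H(x_0,\cdot)}$. By polynomial growth we may integrate by parts, and we get
\[
 \int_Hf\chi\leq\eps\,\sup|\Xi|\int_H\chi.
\]
Suppose that $f$ is not identically zero. By minimality and compactness, there are $R,c_0>0$ such that the integral of $f$ over each ball $B(y,R)\subset H$ is at least $c_0$. Multiply this inequality by $\chi(y)$ and integrate in $y$. By bounded geometry, $\int_Hf\chi\geq c_1\int_H\chi$ with $c_1>0$ independent of $\eps$. For small $\eps$ this is a contradiction. Hence $U_1=U_2$.
\end{proof}

\end{document}
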